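\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\pa}{\partial}
\newcommand{\vs}{\varsigma}
\newcommand{\ls}{\lesssim}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bI}{\mathbf{I}}
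\newcommand{\bN}{\mathbf{N}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Euler limits of the Boltzmann equation in smooth domains]{Euler limits of the Boltzmann equation with specular reflection in arbitrary smooth domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We justify the incompressible Euler limit for strong solutions of the hard sphere Boltzmann equation with specular reflection in any smooth bounded three-dimensional domain, convex or not. The Mach number $\de$ and the ratio $\ka/\de$ of the Knudsen number to the Mach number may tend to zero at unrelated speeds. For well-prepared data the limit holds on any time interval on which the Euler solution is smooth. The rate in $L^r$, $2\le r\le\infty$, is $\de+(\ka/\de)^{\frac12+\frac1{2r}}$, and we prove a matching lower bound. The same argument gives the compressible Euler limit in any smooth bounded domain, with no restriction on the amplitude of the flow. No Knudsen layer equation is solved. Instead, a relative entropy estimate around a non-Maxwellian state shows that an approximation of accuracy $o(\ka^{3/2})$ is sufficient.
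\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
The subject of this paper is the initial boundary value problem
\begin{equation}\label{BE}
\cT F:=\de\,\pa_tF+v\cdot\nabla_xF=\frac1\ka Q(F,F),\qquad F|_{t=0}=F^\ini\ge0,
\end{equation}
for $(x,v)\in\Omega\times\R^3$. Here $\ka$ is the Knudsen number, and $\de\in(0,1]$ is the common value of the Mach and Strouhal numbers. The domain $\Omega$ is a bounded connected open set with $C^\infty$ boundary in $\R^3$ or in $\mathbb T^2\times\R$. The second choice includes the channel $\mathbb T^2\times(0,1)$. The collision operator is that of hard spheres:
\begin{gather*}
Q(F_1,F_2)=Q^+(F_1,F_2)-\nu(F_1)F_2,\qquad B=|(v-v_*)\cdot\omega|,\\
Q^+(F_1,F_2)=\int_{\R^3\times\mathbb S^2}BF_1(v_*')F_2(v')\,d\omega dv_*,\qquad \nu(F_1)=\int_{\R^3\times\mathbb S^2}BF_1(v_*)\,d\omega dv_*,
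\end{gather*}
with $v'=v-[(v-v_*)\cdot\omega]\omega$ and $v_*'=v_*+[(v-v_*)\cdot\omega]\omega$. With $n$ the outward unit normal, the gas is reflected specularly:
\begin{equation}\label{BC}
F(t,x,v)=F(t,x,R_xv),\qquad R_xv=v-2(v\cdot n)n,\qquad x\in\pa\Omega .
\end{equation}
The Reynolds number is $\de/\ka$, so the viscous boundary layer has thickness
\[
\ve:=\sqrt{\ka/\de}.
\]
The incompressible Euler regime is $\de\to0$, $\ve\to0$. The compressible one is $\de=1$, $\ve\to0$.

For the compressible Euler limit, the Hilbert expansion was justified without boundary by Caflisch \cite{Caf}, and in the $L^2$--$L^\infty$ framework of \cite{Guo} by Guo, Jang and Jiang \cite{GJJ}. Guo, Huang and Wang \cite{GHW} treated the specularly reflecting half-space, and \cite{JLT} allows a small accommodation coefficient. Curvature makes the Knudsen layers much harder to construct. Huang, Ouyang and Wang \cite{HOW} overcame this for the two-dimensional disk by means of a geometric correction.

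For the incompressible Euler limit, renormalized solutions have been studied by the relative entropy method of Yau \cite{Yau}; see \cite{BGP0,LM,SR03}, and \cite{SR09,BGP} for domains with boundary. That theory does not provide unique solutions or uniform convergence. Strong solutions were obtained on the torus by De Masi, Esposito and Lebowitz \cite{DEL}, and Bae and Kim \cite{BK} recently dispensed with expansions in the absence of boundaries. For a flat wall with diffuse or Maxwell reflection there are results for analytic data and particular relations between $\de$ and $\ka$ \cite{JK,CJK,JWWZ}. The closest work is that of Huang, Wang, Wang and Xiao \cite{HWWX}. They justify a multi-scale Hilbert expansion for \eqref{BE}--\eqref{BC} in the channel when
\begin{equation}\label{HW}
\de=\ve^{N-2},\qquad\ka=\ve^N,\qquad N\ge3\ \text{an integer},
\end{equation}
and obtain convergence at the rate $O(\ve)$.

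We remove both the flatness of the wall and the relation between $\de$ and $\ka$, and we determine the exact rate. To our knowledge, neither Euler limit was known for strong solutions in a general three-dimensional domain.

\subsection{Asymptotic expansion}
Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. In the incompressible regime one expects
\[
F\approx\mu+\de\mathfrak g,\qquad \mathfrak g:=\Big\{\rho^E+u^E\cdot v+\theta^E\frac{|v|^2-3}2\Big\}\mu,
\]
where
\begin{equation}\label{IE}
\left\{\begin{aligned}
&\pa_tu^E+u^E\cdot\nabla u^E+\nabla\pi^E=0,\qquad \dv u^E=0,\qquad u^E\cdot n|_{\pa\Omega}=0,\\
&\pa_t\theta^E+u^E\cdot\nabla\theta^E=0,\qquad \rho^E+\theta^E=p^E\ \text{(a constant)}.
\end{aligned}\right.
\end{equation}
Our approximate solution is, up to a truncation of large velocities,
\[
M+\ka G_1+\ka^2G_2+\ka^3G_3+\hat F .
\]
Here $M$ is a local Maxwellian, the $G_j$ are its Chapman--Enskog corrections, and $\hat F$ is an explicit term of size $\ka^2\de$ supported within distance $\ka$ of the wall. The parameters of $M$ contain a viscous layer of thickness and relative amplitude $\ve$. Write $w_\tau=w-(w\cdot n)n$ and $\bS u=\nabla u+\nabla u^{\mathsf T}-\frac23(\dv u)I$. The layer is present as soon as the Euler flow violates the slip or the adiabatic condition, that is,
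\begin{equation}\label{gen}
\big((\bS u^E\,n)_\tau,\ \pa_n\theta^E\big)\not\equiv0\quad\text{on }[0,T]\times\pa\Omega .
\end{equation}

\subsection{Main results}
We use the norms $\|g\|_{r,b}:=\|\mu^{-b}g\|_{L^r(\Omega\times\R^3)}$. The billiard flow in $\Omega$ is defined for all times outside a null set of $\Omega\times\R^3$, and it preserves $|v|$ and Lebesgue measure \cite[Chapter 6]{CFS}. A \emph{solution} of \eqref{BE}--\eqref{BC} is a function $F\ge0$, with $\sup_t\|F\|_{\infty,b}<\infty$ for some $b>0$, which satisfies the integrated form of \eqref{BE} along almost every billiard trajectory.

\begin{theorem}\label{thm1}
Let $(\rho^E,u^E,\theta^E,\pi^E)\in C^\infty([0,T]\times\overline\Omega)$ solve \eqref{IE}, and let $\frac12<b<1$. There are $c_0,c,C>0$, depending only on $\Omega,T,b$ and this solution, with the following property. For all $\de,\ve\in(0,c_0]$ there is a function $F_*(x,v)>0$ such that, whenever $F^\ini\ge0$ and
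\begin{equation}\label{data}
\fd:=\|F^\ini-F_*\|_{\infty,b}+\ka^{-3/2}\|F^\ini-F_*\|_{2,b}\le c_0,
\end{equation}
the problem \eqref{BE}--\eqref{BC} has a unique solution on $[0,T]$. For $2\le r\le\infty$ it satisfies
\begin{equation}\label{rate}
E_r:=\sup_{0\le t\le T}\Big\|\frac{F-\mu}\de-\mathfrak g\Big\|_{r,\frac12}\le C\Big(\de+\ve^{1+\frac1r}+\frac{\ka^{3/r}}\de\,\fd\Big).
\end{equation}
If \eqref{gen} holds, then also $E_r\ge c(\de+\ve^{1+\frac1r})$.
\end{theorem}

The last term of \eqref{rate} is bounded by the others if $r\le3$, and for every $r$ if $\fd\le\de(\de+\ve)$. Under \eqref{gen}, the exact rates are then $\de+(\ka/\de)^{3/4}$ in $L^2$ and $\de+(\ka/\de)^{1/2}$ in $L^\infty$.

\begin{theorem}\label{thm2}
Let $\de=1$. Let $(\varrho^E,u^E,\Theta^E)\in C^\infty([0,T]\times\overline\Omega)$, with $\varrho^E,\Theta^E>0$ and $u^E\cdot n|_{\pa\Omega}=0$, solve the compressible Euler equations of a monatomic ideal gas. Denote its local Maxwellian by $M^E$, and let $0<b<1/\max\Theta^E$. There are $c_0,c,C>0$ and, for each $\ka\le c_0$, a function $F_*>0$ such that, whenever $F^\ini\ge0$ and
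\[
\fd:=\|F^\ini-F_*\|_{\infty,b}+\ka^{-3/2}\big\|(F^\ini-F_*)/\sqrt{F_*}\big\|_{L^2}\le c_0,
\]
the problem \eqref{BE}--\eqref{BC} has a unique solution on $[0,T]$, and
\[
\sup_{0\le t\le T}\|F-M^E\|_{r,\frac b2}\le C\big(\ka^{\frac12+\frac1{2r}}+\ka^{\frac3r}\fd\big),\qquad 2\le r\le\infty .
\]
If \eqref{gen} holds with $\theta^E=\log\Theta^E$, the left side is at least $c\ka^{\frac12+\frac1{2r}}$.
\end{theorem}

\begin{remark}
When lengths are measured in mean free paths, \eqref{data} asks only that $F^\ini-F_*$ be small in $L^2\cap L^\infty$. In the scaling \eqref{HW} it admits perturbations of size $c_0\ve^{3N/2}$ in $L^2$ and $c_0$ in $L^\infty$. The corresponding sizes in \cite{HWWX} are $o(\ve^{4N-4})$ and $o(\ve^{N-1})$. Theorem \ref{thm2} does not need the condition $\max\Theta^E<2\min\Theta^E$ used in \cite{GJJ,GHW,HOW}.
\end{remark}

\begin{remark}
As in \cite{HWWX}, the data are well prepared. The function $F_*$ is the value at $t=0$ of the approximate solution in Proposition \ref{kin}, and in Theorem \ref{thm1} it equals $\mu+\de\mathfrak g(0)+O(\de(\de+\ve))$. We do not treat initial layers or fast acoustic waves. Unlike \cite{HWWX}, we do not expand $F$ to arbitrary order, and we take the Euler flow $C^\infty$ to avoid counting derivatives.
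\end{remark}

The proof has three ingredients. The first is a stability theorem which needs an approximate solution of accuracy only $o(\ka^{3/2})$. We use the relative entropy with respect to the approximate solution itself, which is not a Maxwellian. This estimate closes as soon as the remainder is bounded, whereas the usual $L^2$ estimate needs it to be $O(\sqrt{\ka\de})$. The $L^\infty$ bound comes from Guo's double Duhamel argument \cite{Guo,GJJ}. At the scale $\ka$ the wall is almost flat and only one reflection matters; this is the stretching idea of Guo, Jung and Zhou \cite{GJZ}, see also \cite{Med}.

The second ingredient is a parity argument. Once the fluxes of mass, tangential momentum and energy through the wall vanish, the Chapman--Enskog approximation violates \eqref{BC} by only $O(\ka^2\de)$. A cutoff removes this defect within the required accuracy, so Knudsen layers are not needed.

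The third is a construction of the fluid state that is uniform in $(\de,\ve)$. Its error must be small compared with a product of powers of $\de$ and $\ve$, so a double power series is not enough. We first expand in $\ve$ with coefficients that depend on $\de$, using weak viscous layers as in \cite{IS,WW,GHW} and low Mach number estimates as in \cite{Sch}. We then gain powers of $\de$ by solving incompressible viscous problems. For uniform estimates on the Navier--Stokes--Fourier system itself in this double limit, see \cite{Sun}.

Section \ref{s2} reduces the expansion to a fluid system with boundary conditions. Section \ref{s3} solves the auxiliary problems, and Section \ref{s4} builds the approximate solution. The stability theorem and the main results are proved in Section \ref{s5}. The facts used about the collision operator are proved in Appendix \ref{app}.

\medskip
\noindent\textbf{Notations.} The constants in $\ls$ and $O(\cdot)$ do not depend on $\de$ or $\ka$, and $\jv=(1+|v|^2)^{1/2}$. We write $d=\operatorname{dist}(x,\pa\Omega)$. In a fixed collar $\{d<2d_*\}$ we use the coordinates $x=y-d\,n(y)$, $y\in\pa\Omega$, with volume element $J\,dy\,dd$, and we set $n(x)=n(y)=-\nabla d$. The function $\chi\in C_c^\infty([0,1))$ equals $1$ near $0$.

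\section{Reformulation of the expansion and boundary conditions}\label{s2}

\subsection{Chapman--Enskog expansion}
A fluid state is a function $U=(p,u,\sigma)$ of $(t,x)$ with values in $\R\times\R^3\times\R$. We set
\[
\theta=\sigma+\tfrac25p,\quad\rho=p-\theta,\quad\Theta=e^{\de\theta},\quad \mathbf c=v-\de u,\quad
M=\frac{e^{\de\rho}}{(2\pi\Theta)^{3/2}}\exp\Big(-\frac{|\mathbf c|^2}{2\Theta}\Big).
\]
The pressure is $e^{\de p}$, and $M$ depends on $U$ only through $\mm=\de U\in\R^5$. We call $g$ \emph{microscopic} if $\int(1,v,|v|^2)g\,dv=0$. Let $\bP g$ be the element of $\operatorname{span}\{1,v,|v|^2\}M$ for which $g-\bP g$ is microscopic, and put
\[
\bL g=-Q(M,g)-Q(g,M)=\nu(M)g-K_Mg,\qquad [g]_a=\sup_vM^{-a}|g| .
\]
Let $\sG$ be the class of functions $g(\mm,v)$, smooth in $\mm$, such that $[\pa_\mm^\alpha g]_a$ is locally bounded in $\mm$ for all $\alpha$ and all $a<1$. Since $M'M_*'=MM_*$, we have for $a>0$ and $\mm$ bounded
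\begin{equation}\label{Qb}
|Q^+(g_1,g_2)|+|\nu(g_1)g_2|\ls\jv M^a[g_1]_a[g_2]_a .
\end{equation}

\begin{lemma}\label{coll}
Let $\mm$ range over a compact set.
\begin{enumerate}
\item One has $\nu(M)\ge\nu_0\jv$ with $\nu_0>0$. If $0<b<1/\max\Theta$, then
\[
Q^+(M,|g|)+Q^+(|g|,M)+\nu(|g|)M\le\mu^b(v)\int\bar k(v,v')\frac{|g(v')|}{\mu^b(v')}\,dv',
\]
where $\bar k=C|\xi|^{-1}\exp\{-c|\xi|^2-c(v\cdot\xi/|\xi|)^2\}$ and $\xi=v-v'$. Moreover $\int\bar k\,dv'\ls\jv^{-1}$.
\item Let $\frac12<a<1$. For microscopic $g$ with $[g]_a<\infty$ there is a unique microscopic $\bL^{-1}g$ with $\bL\bL^{-1}g=g$ and $[\bL^{-1}g]_a\ls[g]_a$.
\item The class $\sG$ is stable under multiplication by $v$ and under $Q$, $\bP$ and $\bL^{-1}(\bI-\bP)$.
\end{enumerate}
\end{lemma}

Define $G_0=M$ and
\[
G_j=\bL^{-1}\Big\{\sum_{i=1}^{j-1}Q(G_i,G_{j-i})-(\bI-\bP)\cT G_{j-1}\Big\}\quad(j=1,2,3),\qquad \cF_1=\sum_{j=0}^3\ka^jG_j .
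\]
Then
\begin{equation}\label{CE}
\cT\cF_1-\frac1\ka Q(\cF_1,\cF_1)=\bP\cT\cF_1+\mathcal Z,\qquad
\mathcal Z=\ka^3(\bI-\bP)\cT G_3-\sum_{\substack{1\le i,l\le3\\ i+l\ge4}}\ka^{i+l-1}Q(G_i,G_l),
\end{equation}
and $\mathcal Z$ is microscopic.

An \emph{expression of order $j$} is a finite sum of terms $\de^ig(\de U)\,\pa^{\alpha_1}U\cdots\pa^{\alpha_l}U$. Here $i\ge0$, $\pa=(\pa_t,\nabla_x)$, $|\alpha_s|\ge1$, $\sum|\alpha_s|=j$, each factor is one component, and $g$ is a smooth function or an element of $\sG$. By Lemma \ref{coll}, $\de^{-1}G_j$ is an expression of order $j$ for $j\ge1$. Likewise $\de^{-1}\mathcal Z$ is a sum of expressions of order $j=4,5,6$, multiplied by $\ka^{j-1}$. The first correction is
\begin{equation}\label{G1}
G_1=-\de\,\bL^{-1}\Big\{\Big(\frac{\mathbf c\otimes \mathbf c:\bS u}{2\Theta}+\Big(\frac{|\mathbf c|^2}{2\Theta}-\frac52\Big)\mathbf c\cdot\nabla\theta\Big)M\Big\}.
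\end{equation}

\subsection{The fluid system}
By \eqref{G1} and isotropy, the normalized stress and heat flux are
\begin{equation}\label{flux}
\begin{aligned}
(\Sigma,\mathfrak q)&:=\frac1{\ka\de}\int\big(\mathbf c\otimes \mathbf c,\tfrac12|\mathbf c|^2\mathbf c\big)(\cF_1-M)\,dv\\
&\phantom{:}=-(\lambda_1\bS u,\lambda_2\nabla\theta)+\ka\,(\text{order }2)+\ka^2(\text{order }3),
\end{aligned}
\end{equation}
where the viscosity $\lambda_1$ and the conductivity $\lambda_2$ are smooth positive functions of $\de U$. Put
\[
D=\pa_t+u\cdot\nabla,\qquad A=\diag(\tfrac35,\Theta^{-1}I_3,1),\qquad \cW U=(\dv u,\nabla p,0),\qquad \mathfrak h=\dv\mathfrak q+\de\,\Sigma:\nabla u,
\]
and
\[
\bE(U)=ADU+\de^{-1}\cW U,\qquad \bN(U)=\bE(U)+\ve^2e^{-\de p}\big(\tfrac25\mathfrak h,\ \dv\Sigma,\ \tfrac25\mathfrak h\big).
\]
The equation $\bE(U)=0$ is the compressible Euler system. The singular part $\de^{-1}\cW$ has constant coefficients. Writing $\bN=(\bN_1,\bN_2,\bN_3)\in\R\times\R^3\times\R$ and using that $\cF_1-M$ is microscopic, we compute
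\begin{equation}\label{mom}
\int\big(1,\mathbf c,\tfrac12|\mathbf c|^2\big)\cT\cF_1\,dv=\de^2\big(e^{\de\rho}(\bN_1-\bN_3),\ e^{\de p}\bN_2,\ \tfrac52e^{\de p}\bN_1\big).
\end{equation}
Hence $[\bP\cT\cF_1]_a\ls\de^2|\bN(U)|$ when $\de U$ is bounded.

\subsection{Boundary conditions}
We always impose $u\cdot n=0$ on $\pa\Omega$. There $M$ is even under $R_y$, and $\bL$ commutes with $R_y$. Let $g^\odd(v)=\frac12(g(v)-g(R_yv))$ and
\[
\bB(U)=\big((\Sigma n)_\tau,\ \mathfrak q\cdot n\big)\big|_{\pa\Omega}.
\]
Only the odd part of $\cF_1$ contributes to these fluxes, and
\begin{equation}\label{bflux}
\int(v\cdot n)\big(1,\mathbf c,\tfrac12|\mathbf c|^2\big)\cF_1^\odd\,dv=\ka\de\,(0,\bB(U)).
\end{equation}
Our task is therefore to solve $\bN(U)=0$ and $\bB(U)=0$ with high accuracy.

\section{Existence of solutions for the auxiliary systems}\label{s3}

We treat two limits together:
\[
\text{(I)}\quad(\de,\ve)\to(0,0),\qquad\qquad\text{(II)}\quad\de=1,\ \ve\to0 .
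\]
All unknowns are families of $C^\infty$ functions indexed by $(\de,\ve)$. A bound on a seminorm is required only for parameters close enough to the limit, and the threshold may depend on the seminorm.

To avoid compatibility conditions we work on $I=[-1,T]$. All unknowns, sources and boundary data vanish for $t\le-\frac12$, and the Euler flow is created by a force acting during $t<0$.

Let $\sI$ be the class of families bounded in every $C^m(I\times\overline\Omega)$, and let $\sN=\bigcap_k\ve^k\sI$. We use the same letters for functions on $I\times\pa\Omega$. Let $\sB$ be the class of families supported in $\{d\le d_*\}$ with
\[
|(\ve\pa_d)^j\pa_{t,y}^\alpha f|\ls(1+d/\ve)^{-l}\qquad\text{for all }j,\alpha,l .
\]
Then $\sI+\sB$ is an algebra, stable under composition with smooth functions vanishing at $0$, and $\sB$ is an ideal in it. Moreover
\begin{equation}\label{calc}
\pa_{t,y}\sB\subset\sB,\qquad\pa_d\sB\subset\ve^{-1}\sB,\qquad d\,\sB\subset\ve\sB,\qquad\int_d^\infty\sB\subset\ve\sB,
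\end{equation}
and elements of $\sB$ are $O(\ve^{1/r})$ in $L^r(\Omega)$.

\subsection{A linear Euler system}
For given smooth $(u,\theta)$ with $u\cdot n|_{\pa\Omega}=0$ and a smooth matrix $\mathsf C$, consider the problem for $V=(q,w,\vs)$
\begin{equation}\label{LE}
ADV+\de^{-1}\cW V+\mathsf CV=f,\qquad w\cdot n|_{\pa\Omega}=0 .
\end{equation}
This system is symmetric hyperbolic. Its boundary matrix has constant rank $2$ on $\pa\Omega$, and the boundary condition is maximal nonnegative. For such problems with $C^\infty$ coefficients, each $C^\infty$ source vanishing in the past gives a unique $C^\infty$ solution vanishing in the past \cite{Rau,Gues,Sec}. The solution map is continuous on $C^\infty$ by the closed graph theorem, which is all we need in case (II). For case (I), let $\tn V_m^2=\sum_{j\le m}\|\pa_t^jV\|^2_{H^{m-j}(\Omega)}$.

\begin{lemma}\label{ac}
Let $m\ge4$ and $\sup_t\tn{(u,\theta,\mathsf C)}_m\le\Lambda$. There are $\de_0,C>0$, depending only on $m,\Lambda,\Omega,T$, such that $\sup_t\tn V_m\le C\sup_t\tn f_m$ for $\de\le\de_0$.
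\end{lemma}

\noindent\textbf{Proof.} Let
\[
\mathcal Y=\sum_{j\le m}\int_\Omega A\pa_t^jV\cdot\pa_t^jV+\tn\vs_m^2+\tn{\curl w}_{m-1}^2 .
\]
Time derivatives preserve the boundary condition and commute with $\cW$, which is skew-symmetric. So $\de^{-1}$ does not appear in the energy identity for $\pa_t^jV$. It is also absent from the equation for $\vs$ and from
\[
\Theta^{-1}D\curl w=\curl(f-\mathsf CV)_2-\nabla\Theta^{-1}\times Dw-\Theta^{-1}[\curl,u\cdot\nabla]w .
\]
These two are transport equations along a field tangent to $\pa\Omega$. The Sobolev product and commutator estimates give $\mathcal Y'\ls\tn V_m^2+\tn f_m^2$.

Next, \eqref{LE} gives $\tn{(\dv w,\nabla q)}_{m-1}\ls\de(\tn V_m+\tn f_m)$. Apply the elliptic estimate
\[
\|w\|_{H^l}\ls\|\dv w\|_{H^{l-1}}+\|\curl w\|_{H^{l-1}}+\|w\|_{L^2}\qquad(w\cdot n=0)
\]
to $\pa_t^{m-l}w$, $1\le l\le m$. This yields $\tn V_m^2\ls\mathcal Y+\de^2\tn V_m^2+\tn f_m^2$. For small $\de$ the middle term is absorbed, and Gronwall's inequality finishes the proof. \hfill$\square$

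\subsection{A linear parabolic system}
Let $Y(t,y,z)\in T_y\pa\Omega\times\R$, with $z\ge0$. Consider
\begin{equation}\label{Pr}
\pa_tY+\nabla_{u}Y+\gamma z\pa_zY+\mathsf CY-\mathsf D\pa_z^2Y=f,\qquad\pa_zY|_{z=0}=g .
\end{equation}
Here $\nabla_u$ is the covariant derivative along a tangent field $u(t,y)$. The coefficients $u,\gamma,\mathsf C,\mathsf D$ depend on $(t,y)$ and are bounded in $C^\infty$, and $\mathsf D=\diag(\mathsf D_1I_2,\mathsf D_2)$ is uniformly positive. A \emph{profile} is a family bounded in $C^\infty(I\times\pa\Omega;\mathcal S([0,\infty)))$, where $\mathcal S$ is the Schwartz space.

\begin{lemma}\label{pr}
If $f$ is a profile and $g\in\sI$, then \eqref{Pr} has a solution which is a profile.
\end{lemma}

\noindent\textbf{Proof.} Use Lagrangian coordinates for $u$ on $\pa\Omega$, parallel frames along the trajectories, and the variable $\zeta=z\exp(-\int_{-1}^t\gamma)$. Subtract a multiple of $e^{-\zeta}$ to make the boundary condition homogeneous. We obtain
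\[
\pa_tY+\tilde{\mathsf C}Y-\tilde{\mathsf D}\pa_\zeta^2Y=\tilde f,\qquad\pa_\zeta Y|_{\zeta=0}=0 .
\]
The coefficients do not depend on $\zeta$, and the Lagrangian label is a parameter. This one-dimensional parabolic system is solvable. Multiplying by $(1+\zeta^2)^lY$ bounds $Y$ in weighted $L^\infty_tL^2_\zeta\cap L^2_tH^1_\zeta$.

Derivatives in $t$ and in the label satisfy the same boundary condition. In their equations, the terms where a derivative falls on $\tilde{\mathsf D}$ are controlled, after one integration by parts, by the weighted $L^2_tH^1_\zeta$ norms of lower derivatives. So these derivatives obey the same bounds by induction. The higher $\zeta$-derivatives are then read off from the equation. \hfill$\square$

\subsection{A perturbed Stokes system}
Call a family \emph{moderate} if each of its $C^m$ norms is bounded by a power of $\ve^{-1}$.

\begin{lemma}\label{st}
Let $u$ be moderate, with $\|u\|_{C^1}\ls1$ and $u\cdot n|_{\pa\Omega}=0$. Let $\lambda>0$, $j\ge0$ and $f,g\in\de^j\sN$, with $g$ tangential. For small parameters, the problem
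\[
Dw+w\cdot\nabla u+w\cdot\nabla w+\nabla\pi-\lambda\ve^2\Delta w=f,\quad\dv w=0,\quad (w\cdot n,(\bS w\,n)_\tau)|_{\pa\Omega}=(0,g)
\]
has a solution $(w,\pi)\in\de^j\sN$. The same holds for the scalar problem $D\vs-\lambda\ve^2\Delta\vs=f$, $\pa_n\vs|_{\pa\Omega}=g$.
\end{lemma}

\noindent\textbf{Proof.} Let $X^m=\{w:\pa_t^iw\in L^2(I;H^{2m-2i}),\ i\le m\}$, which is an algebra for $m\ge2$. The stationary Stokes problem with slip conditions has the full elliptic regularity \cite{SS,ADN}. We use it to lift $g$ to a divergence free tangent field in $\de^j\sN$.

Consider first the linear problem with $g=0$ and without $w\cdot\nabla w$. The energy estimate involves only $\|\nabla u\|_{L^\infty}$, so $\|w\|_{X^0}\ls\|f\|_{X^0}$. The Stokes operator with slip conditions is self-adjoint and nonnegative. Together with elliptic regularity, this gives maximal regularity from $X^m$ to $X^{m+1}$ for data vanishing in the past. Rescaling time by $\ve^2$, we find for some $K=K(m)$
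\[
\|w\|_{X^{m+1}}+\|\nabla\pi\|_{X^m}\ls\ve^{-K}\big(\|f\|_{X^m}+\|(w,\nabla w)\|_{X^m}\big).
\]
By interpolation, $\|(w,\nabla w)\|_{X^m}\le\iota\|w\|_{X^{m+1}}+C\iota^{-2m-1}\|w\|_{X^0}$ for $0<\iota<1$. Taking for $\iota$ a small multiple of $\ve^K$, we bound the left side by $\ve^{-K'}\|f\|_{X^m}$.

For $m\ge2$ we have $\|w_1\cdot\nabla w_2\|_{X^m}\ls\|w_1\|_{X^{m+1}}\|w_2\|_{X^{m+1}}$, and the data are $O(\de^j\ve^k)$ for every $k$. The contraction principle gives a solution which is $O(\de^j\ve^k)$ in $X^{m+1}$ for every $k$. It does not depend on $m$, by uniqueness, and it is smooth by parabolic regularity. We normalize $\int_\Omega\pi=0$. The scalar problem is handled in the same way with the Neumann Laplacian. \hfill$\square$

\section{The solutions of the expansion}\label{s4}

\subsection{The inviscid state}
In case (I) let $U^E=(p^E,u^E,\theta^E-\frac25p^E)$. In case (II) let $U^E$ be the state whose Maxwellian is $M^E$.

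\begin{lemma}\label{base}
There are $U^0=(p^0,u^0,\sigma^0)\in\sI$ and a force $\ff$ vanishing for $t\ge0$ such that $u^0\cdot n|_{\pa\Omega}=0$ and $\bE(U^0)-\ff\in\ve^2\sI$. On $[0,T]$ one has $U^0-U^E\in\de\sI$ in case (I), and $U^0=U^E$ in case (II).
\end{lemma}

\noindent\textbf{Proof.} Extend $U^E$, and $\pi^E$ in case (I), smoothly to $I$ so that they vanish for $t\le-\frac12$. We use a linear extension operator in $t$, so the conditions $u^E\cdot n=0$ and, in case (I), $\dv u^E=0$ and $\nabla p^E=0$ are kept. In case (II) take $U^0=U^E$ and $\ff=\bE(U^E)$.

In case (I) put $\bar U=U^E+(\de\pi^E,0,0)$. By \eqref{IE}, $\bE(\bar U)=\ff+\de\mathfrak r$, where $\mathfrak r\in\sI$ and $\ff=0$ for $t\ge0$. We can write $\bE(\bar U+V)-\bE(\bar U)=\mathcal A[V]V$. Here $\mathcal A[V]$ is an operator of the form \eqref{LE}, with $A$ and $D$ evaluated at $\bar U+V$, and with $\mathsf C$ a smooth function of $(\de,\bar U,\pa\bar U,V)$. Define smooth functions $V_k$ by $V_0=0$ and $\mathcal A[V_k]V_{k+1}=-\de\mathfrak r$.

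Fix $m\ge4$. Lemma \ref{ac} and induction give $\sup_t\tn{V_k}_{m+1}\ls\de$, uniformly in $k$, when $\de$ is small. For $k\ge1$ the residual $\mathfrak r_k=\bE(\bar U+V_k)-\ff$ satisfies
\[
\mathfrak r_k=(\mathcal A[V_k]-\mathcal A[V_{k-1}])V_k=-\mathcal A[V_k](V_{k+1}-V_k).
\]
Hence $\sup_t\tn{V_{k+1}-V_k}_m\ls\sup_t\tn{\mathfrak r_k}_m\ls\de\sup_t\tn{V_k-V_{k-1}}_m$. For small $\de$ this gives $\tn{\mathfrak r_k}_m\ls2^{-k}$. Take $U^0=\bar U+V_k$, where $k=k(\ve)$ satisfies $2^{-k}\le\ve^2$. \hfill$\square$

\subsection{The viscous state}
Let $\sB_\tau$ be the class of $(0,w,\vs)\in\sB$ with $w\cdot n=0$ in the whole collar. A state $U$ is \emph{admissible} if
\[
U-U^0\in\ve\sB_\tau+\ve^2(\sI+\sB),\qquad u\cdot n|_{\pa\Omega}=0 .
\]
For such a state, by \eqref{calc},
\begin{equation}\label{ord}
\text{every expression of order $j\ge1$ belongs to }\sI+\ve^{1-j}\sB .
\end{equation}
For coefficients in $\sG$ this is understood in each norm $[\,\cdot\,]_a$. In particular $U$ is moderate and bounded in $C^1$.

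\begin{proposition}\label{fl}
There is an admissible state $U$ with
\[
\bN(U)-\ff\in\de^2\sN,\qquad\bB(U)\in\de^2\sN .
\]
It satisfies $U-U^0-\ve\chi(d/d_*)\big(0,Y_1(t,y,d/\ve)\big)\in\ve^2(\sI+\sB)$, where $Y_1$ is a profile and
\begin{equation}\label{Y1}
\pa_zY_1|_{z=0}=\big((\bS u^0\,n)_\tau,\ \pa_n\theta^0\big)+O(\ka).
\end{equation}
\end{proposition}

\noindent\textbf{Proof.} For $k\ge1$ put $k'=\max(k,2)$. We say that an admissible $U$ has \emph{accuracy $k$} if
\[
\bN(U)-\ff=\ve^{k'}\mathfrak r^{\rm i}+\ve^k\mathfrak r^{\rm b},\qquad\bB(U)=\ve^{k-1}g,\qquad\text{with }\mathfrak r^{\rm i},g\in\sI,\ \mathfrak r^{\rm b}\in\sB .
\]
By Lemma \ref{base}, $U^0$ has accuracy $1$.

\smallskip
{\it Step 1. Linearization.} Let $U$ be admissible, and let
\[
W=\ve^{k'}V^{\rm i}+\ve^kV^{\rm b}+\ve^{k+1}Z,\qquad V^{\rm i}\in\sI,\quad V^{\rm b}=(0,w,\vs)\in\sB_\tau,\quad Z\in\sI+\sB,
\]
where the velocities of $V^{\rm i}$ and $Z$ are tangent to $\pa\Omega$. Then $U+W$ is admissible. A superscript $0$ denotes evaluation at $U^0$. The derivative of $\bE$ at $U^0$ is an operator $\bE'=A^0D^0+\de^{-1}\cW+\mathsf C$ with $\mathsf C$ bounded in $C^\infty$. We claim that, modulo $\ve^{k+1}(\sI+\sB)$,
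\begin{equation}\label{lin}
\bN(U+W)-\bN(U)\equiv\ve^{k'}\bE'V^{\rm i}+\ve^k\big(\de^{-1}\cW V^{\rm b}+\mathcal PV^{\rm b}\big)+\ve^{k+1}\de^{-1}\cW Z,
\end{equation}
where
\[
\mathcal PV^{\rm b}=A^0D^0V^{\rm b}+\mathsf CV^{\rm b}-e^{-\de p^0}\ve^2\big(\tfrac25\lambda_2^0\pa_d^2\vs,\ \lambda_1^0\pa_d^2w,\ \tfrac25\lambda_2^0\pa_d^2\vs\big)\in\sB .
\]
We also claim that, modulo $\ve^k\sI$,
\begin{equation}\label{linB}
\bB(U+W)-\bB(U)\equiv\ve^k(\lambda_1^0\pa_dw,\ \lambda_2^0\pa_d\vs)|_{d=0}.
\end{equation}

The term $\de^{-1}\cW$ is linear and has been kept exactly. For the convection terms, note that the normal components of $u^0$ and of the velocity of $V^{\rm i}$ vanish at $d=0$. By \eqref{calc}, differentiation along these fields, or along $w$, preserves $\sB$. The normal component of $u-u^0$ lies in $\ve^2(\sI+\sB)$, so $D-D^0$ maps $\sI+\sB$ into $\ve(\sI+\sB)$. The same holds at the state $U+W$. Thus the nonsingular part of $\bE$ may be linearized at $U^0$, with an error in $\ve^{k+1}(\sI+\sB)$.

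Next, $W$ changes an expression of order $j$ by an element of $\ve^{k-j}(\sI+\sB)$. The higher order fluxes in \eqref{flux} enter $\bN$ as $\ve^2\ka^{j-2}\times(\text{order }j)$ with $j=3,4$. They enter $\bB$ as $\ka^{j-1}\times(\text{order }j)$ with $j=2,3$. Since $\ka\le\ve^2$, in both cases their change lies in $\ve^{k+j-2}(\sI+\sB)$ and may be dropped.

In the remaining viscous terms of $\bN$, products of two first derivatives change by an element of $\ve^{k+1}(\sI+\sB)$. The same is true of the effect of changing the coefficients, because $\ve^2\pa^2U\in\ve(\sI+\sB)$. Only two normal derivatives on $\ve^kV^{\rm b}$ matter, and $\nabla\dv w$ does not contribute because $\dv w\in\sB$. This proves \eqref{lin}. In $\bB$ only one normal derivative on $\ve^kV^{\rm b}$ matters, and $\pa_n=-\pa_d$ gives \eqref{linB}.

\smallskip
{\it Step 2. From accuracy $k$ to accuracy $k+1$.} First solve $\bE'V^{\rm i}=-\mathfrak r^{\rm i}$ with the boundary condition in \eqref{LE}. We have $V^{\rm i}\in\sI$, by Lemma \ref{ac} in case (I) and by continuity in case (II).

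Next take $V^{\rm b}=\chi(d/d_*)(0,Y(t,y,d/\ve))$ with a profile $Y$. Modulo $\ve\sB$, we may freeze the coefficients of $\mathcal P$ at $d=0$ and replace $u^0\cdot\nabla d$ by $\gamma d$, where $\gamma=\pa_d(u^0\cdot\nabla d)|_{d=0}$. The tangential velocity component and the last component of $(A^0)^{-1}\mathcal PV^{\rm b}$ then become the left side of \eqref{Pr}, with
\[
\mathsf D=e^{-\de p^0}\diag(\Theta^0\lambda_1^0I_2,\tfrac25\lambda_2^0).
\]
In the variable $z=d/\ve$, the function $\mathfrak r^{\rm b}$ is a profile. By Lemma \ref{pr} we can choose $Y$ so that these components of $\mathfrak r^{\rm b}+\mathcal PV^{\rm b}$ lie in $\ve\sB$ and $\diag(\lambda_1^0I_2,\lambda_2^0)\pa_zY|_{z=0}=-g$. Then $\bB(U+W)\in\ve^k\sI$, and for some $h_1,h_2\in\sB$
\[
\bN(U+W)-\ff\equiv\ve^k\big(\de^{-1}\dv w+h_1,\ h_2n,\ 0\big)+\ve^{k+1}\de^{-1}\cW Z .
\]
Define
\[
q=-\frac\de\ve\int_d^\infty h_2\in\de\sB,\qquad\phi=-\frac1{\ve J}\int_d^\infty J(\dv w+\de h_1)\in\sB .
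\]
Then $\ve\de^{-1}\nabla q+h_2n\in\ve\sB$ and $\ve\dv(\phi n)=-\dv w-\de h_1$. Since $\int_\Omega\dv w=0$,
\[
\int_{\pa\Omega}\phi=-\frac\de\ve\int_\Omega h_1\in\de\sI .
\]
Let $\psi\in\sI$ have mean zero and solve $\Delta\psi=-|\Omega|^{-1}\int_{\pa\Omega}\phi$, $\pa_n\psi=-\phi$. The last display shows that $\de^{-1}\Delta\psi\in\sI$. Take $Z=(q,\phi n+\nabla\psi,0)$. Its velocity is tangent to $\pa\Omega$, and $U+W$ has accuracy $k+1$. The profile found for $k=1$ is $Y_1$, and it satisfies \eqref{Y1} by \eqref{flux}.

We now stop the iteration at an index $k=k(\de,\ve)$ that tends to infinity slowly. More precisely, we require that the first $k$ seminorms of the first $k$ families $V^{\rm i},V^{\rm b},Z,\mathfrak r^{\rm i},\mathfrak r^{\rm b},g$ be at most $\ve^{-1/2}$. The increments from the third on then sum to an element of $\ve^2(\sI+\sB)$. So the resulting $U$ is admissible, has first layer $Y_1$, and satisfies $\bN(U)-\ff\in\sN$ and $\bB(U)\in\sN$. This completes case (II).

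\smallskip
{\it Step 3. Gain of a factor $\de$.} In case (I), suppose that $U$ is admissible and
\[
\bN(U)-\ff=(\mathfrak r_1,\mathfrak r_2,\mathfrak r_3)\in\de^j\sN,\qquad\bB(U)=(g_1,g_2)\in\de^j\sN .
\]
Let $\bar\lambda_i$ be the value of $\lambda_i$ at $\mm=0$. By Lemma \ref{st}, we can solve successively in $\de^j\sN$
\begin{align*}
&Dw+w\cdot\nabla(u+w)+\nabla\pi-\bar\lambda_1\ve^2\Delta w=-\mathfrak r_2,\quad\dv w=0,&&w\cdot n=0,\quad\bar\lambda_1(\bS w\,n)_\tau=g_1,\\
&D\vs+w\cdot\nabla(\sigma+\vs)-\tfrac25\bar\lambda_2\ve^2\Delta\vs=-\mathfrak r_3,&&\bar\lambda_2\pa_n\vs=g_2,\\
&\Delta\psi+\tfrac35\beta'(t)=-\mathfrak r_1-\tfrac35w\cdot\nabla p+\tfrac25\bar\lambda_2\ve^2\Delta\vs,&&\pa_n\psi=0 .
\end{align*}
In the last line $\beta'$ is fixed by the solvability condition, $\beta(-1)=0$, and $\psi$ has mean zero. Put
\[
W=(\beta+\de\pi,\ w+\de\nabla\psi,\ \vs)\in\de^j\sN .
\]
Every smooth function of $\de U$ differs from its value at $0$ by $\de$ times a moderate family, and $\ka=\de\ve^2$. So each term of $\bN(U+W)-\bN(U)$ and $\bB(U+W)-\bB(U)$ not displayed in the three problems above is $\de$ times a moderate family times an element of $\de^j\sN$. Thus the residuals of $U+W$ lie in $\de^{j+1}\sN$. Since $\sN\subset\ve^2\sI$, the state $U+W$ is admissible, with the same $Y_1$. Applying this step for $j=0$ and $j=1$ proves the proposition. \hfill$\square$

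\subsection{The approximate kinetic solution}
From now on $t\in[0,T]$, so $\ff=0$. Let $M$ be the Maxwellian of the state in Proposition \ref{fl}.

\begin{proposition}\label{kin}
Let $\frac12<a<1$. For small parameters there is a function $\cF$, of class $C^1$ in $(t,x)$, which satisfies \eqref{BC} and
\begin{gather}
\cT\cF=\ka^{-1}Q(\cF,\cF)+S_0+S_1,\qquad S_1\text{ microscopic},\label{H1}\\
\tfrac12M\le\cF\le2M,\qquad[\cF-M]_a\le\Lambda\ka\de,\qquad[S_0]_a+[S_1]_a\le\Lambda\de,\label{H2}
\end{gather}
with $\Lambda$ independent of the parameters. Moreover
\begin{equation}\label{H3}
\cE:=\sup_{0\le t\le T}\Big(\de^{-1}\big\|[S_0]_a\big\|_{L^2(\Omega)}+\ve\big\|[S_1]_a\big\|_{L^2(\Omega)}\Big)\ls\ka^{3/2}\de\ve .
\end{equation}
\end{proposition}

\noindent\textbf{Proof.} In Steps 1 and 2, $O(\cdot)$ refers to $[\,\cdot\,]_{a_1}$ for every fixed $a_1<1$. This allows us to absorb powers of $v$, and to exchange Maxwellians whose parameters differ by $O(\ka)$.

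\smallskip
{\it Step 1. The defect at the wall.} We show that on $\pa\Omega$
\begin{equation}\label{odd}
\cF_1^\odd=O(\ka^2\de),\qquad\pa_{t,y}\cF_1^\odd=O(\ka^2\de).
\end{equation}
The definition of $G_j$ is invariant under orthogonal transformations of $(x,v)$. Hence $G_j(t,y,R_yv)$ is the expression $G_j(t,y,v)$ evaluated on the derivatives of the mirror image of $U$ in the tangent plane at $y$. These depend smoothly on $y$, so no derivative in $v$ is needed. All the bounds below hold also after applying $\pa_{t,y}$.

We have $M^\odd=0$, and $G_3^\odd=O(\de\ve^{-2})$ by \eqref{ord}. In $\de^{-1}G_2$, the second derivatives of $U$ occur linearly, with coefficients depending only on $\de$ and $\de U$. The reflection fixes $\de U$, because $u\cdot n=0$. The first derivatives of $U$ are $O(1)$. So are the second derivatives with at most one normal direction, and so is $n\cdot\pa_n^2u=\pa_d^2(u\cdot n)$, by admissibility. The remaining ones are $\pa_n^2p$, $\pa_n^2\sigma$ and $(\pa_n^2u)_\tau$, and the reflection fixes them. Therefore $G_2^\odd=O(\de)$.

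It follows from \eqref{flux} and \eqref{bflux} that
\[
\big(\lambda_1(\bS u\,n)_\tau,\ \lambda_2\pa_n\theta\big)=-\bB(U)+O(\ka+\ka^2\ve^{-2})=O(\ka).
\]
By \eqref{G1}, $\de^{-1}G_1^\odd$ is a linear combination of $(\bS u\,n)_\tau$ and $\pa_n\theta$ whose coefficients are polynomials in $n$ with values in $\sG$. So $G_1^\odd=O(\ka\de)$, and \eqref{odd} follows.

\smallskip
{\it Step 2. Removal of the defect.} Let $\hat F=-\chi(d/\ka)\cF_1^\odd(t,y,v)$ and $\cF_2=\cF_1+\hat F$. Then $\cF_2$ satisfies \eqref{BC}, and $\cF_2-M=O(\ka\de)$ by \eqref{ord}. Put $\mathcal Z_1=\ka^{-1}\chi'(d/\ka)(v\cdot n)\cF_1^\odd$. By \eqref{CE}, $\cF_2$ satisfies \eqref{H1} with
\begin{align*}
S_1&=\mathcal Z+(\bI-\bP)\mathcal Z_1-\ka^{-1}\{Q(\cF_2,\cF_2)-Q(\cF_1,\cF_1)\},\\
S_0&=\bP\cT\cF_1+\bP\mathcal Z_1-\chi(d/\ka)\cT\big(\cF_1^\odd(t,y,v)\big).
\end{align*}
By \eqref{ord} and $\ka\le\ve^2$, the term $\mathcal Z$ is $O(\de\ka^3\ve^{-3})$ pointwise and $O(\de\ka^3\ve^{-5/2})$ in $L^2(\Omega)$. The other two terms of $S_1$ are $O(\ka\de)$ and supported in $\{d\le\ka\}$. Hence $S_1=O(\de)$ pointwise and $S_1=O(\ka^{3/2}\de)$ in $L^2(\Omega)$.

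By \eqref{mom}, \eqref{bflux}, \eqref{odd} and Proposition \ref{fl}, the three terms of $S_0$ are respectively $O(\de^4\ve^4)$, $O(\de^3\ve^4)$ and $O(\ka^2\de)$. The last two are supported in $\{d\le\ka\}$. Hence $S_0=O(\de)$ pointwise, and its $L^2(\Omega)$ norm is $O(\de^{7/2}\ve^4)=O(\ka^{3/2}\de^2\ve)$.

\smallskip
{\it Step 3. Positivity.} Set $\cF=M+\mathbf 1_{\{|v|^2\le L\log(1/\ka)\}}(\cF_2-M)$. The cutoff commutes with $\cT$ and preserves \eqref{BC}. Fix $a_2\in(a,1)$. Choose $L$ so large that $M^{(1+a_2)/2}\ls\ka^{10}M^{a_2}$ where the cutoff vanishes. Since $\cF_2-M=O(\ka\de)$ and $\cT(\cF_2-M)=O(\de)$, the truncation changes the residual by a term whose norm $[\,\cdot\,]_a$ is $O(\ka^{10}\de)$. We put this term into $S_0$.

Finally choose $a_1<1$ so close to $1$ that $M^{a_1-1}\ls\ka^{-1/2}$ where the cutoff equals $1$. Then $|\cF-M|\ls\ka^{1/2}M$, which gives the first inequality in \eqref{H2}. \hfill$\square$

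\section{Entropy--$L^\infty$ method: proof of Theorems \ref{thm1} and \ref{thm2}}\label{s5}

The relative entropy
\[
H(F|\cF)=\int_{\Omega\times\R^3}\Big(F\log\frac F\cF-F+\cF\Big)
\]
lies between $\int(\sqrt F-\sqrt\cF)^2$ and $\int(F-\cF)^2/\cF$. The following theorem does not depend on how $\cF$ was constructed.

\begin{theorem}\label{stab}
Let $\mathcal K\subset\R^5$ be compact, and let $0<b'<b<1/\max_{\mathcal K}\Theta$. Fix $a\in(\frac12,1)$ with $a>b\max_{\mathcal K}\Theta$ and $2(1-a)<b\min_{\mathcal K}\Theta$. Let $M$ be a local Maxwellian with parameters in $\mathcal K$. Let $\cF$ be $C^1$ in $(t,x)$ and satisfy \eqref{BC}, \eqref{H1} and \eqref{H2}, and define $\cE$ as in \eqref{H3}. For $F^\ini\ge0$ put
\[
R^\ini=F^\ini-\cF(0),\qquad\eta=H(F^\ini|\cF(0))^{1/2}+\cE .
\]
There is $c_0>0$, depending only on $\Omega,T,\mathcal K,a,b,b',\Lambda$, such that the following holds. If $\ka\le\de\le1$, $\ka\le c_0$ and $\|R^\ini\|_{\infty,b}+\ka^{-3/2}\eta\le c_0$, then \eqref{BE}--\eqref{BC} has a unique solution $F=\cF+R$ on $[0,T]$, and
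\begin{gather}
H(F|\cF)^{1/2}+\|R\|_{2,b/2}\ls\eta,\label{e1}\\
\|R\|_{\infty,b}\ls\|R^\ini\|_{\infty,b}+\ka^{-3/2}\eta+\ka\de,\label{e2}\\
\|R\|_{2,b'}\ls\|R^\ini\|_{2,b'}+\eta .\label{e3}
\end{gather}
\end{theorem}

We write $S=S_0+S_1$, $[\,\cdot\,]=[\,\cdot\,]_a$ and $H=H(F|\cF)$. The choice of $a$ gives
\begin{equation}\label{wt}
M^a\ls\mu^b,\qquad\int\jv^2M^{2a-2}\mu^b\,dv\ls1 .
\end{equation}

\subsection{Relative entropy estimate for the remainder}

\begin{lemma}\label{ent}
Let $F$ be a solution on $[0,t_1]$, $t_1\le T$, with $\|R\|_{\infty,b}\le1$. Then \eqref{e1} holds on $[0,t_1]$.
\end{lemma}

\noindent\textbf{Proof.} {\it Step 1. The entropy identity.} Let $f=F/\cF$, $\Phi=ff_*$ and $\Psi=(f-1)(f_*-1)$. For a function $\varphi$ of $v$ write $\{\varphi\}=\varphi'+\varphi_*'-\varphi-\varphi_*$. Then
\begin{equation}\label{alg}
\{f\}=(\Phi'-\Phi)-(\Psi'-\Psi).
\end{equation}
For $\iota>0$, differentiate $\cF\,((f+\iota)\log(f+\iota)-f+1)$ along billiard trajectories. The result is
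\[
\cT F\log(f+\iota)+\cT\cF\,(\iota\log(f+\iota)+1-f).
\]
Integrate in $(t,x,v)$, using that the flow preserves measure, and let $\iota\downarrow0$. We have $F\ls\mu^b$ and $\log(1+f)\ls\jv^2$. By \eqref{wt}, dominated convergence applies to all terms except $Q^+(F,F)\log(f+\iota)$. That term converges monotonically, and its limit is integrable because the other terms have finite limits. Thus, in integrated form,
\[
\de H'=\frac1\ka\int\big(Q(F,F)\log f-Q(\cF,\cF)(f-1)\big)-\int S(f-1).
\]
By the collision symmetries, the first integral is $\frac12\int B\cF\cF_*\big(\Phi\log(\Phi'/\Phi)-\{f\}\big)$. Using \eqref{alg}, we obtain
\begin{equation}\label{id}
\de H'+\frac1\ka\mathcal D=\frac1{2\ka}\int B(\cF'\cF_*'-\cF\cF_*)\Psi-\int S(f-1),
\end{equation}
where
\[
\mathcal D=\frac12\int B\cF\cF_*\Big(\Phi\log\frac\Phi{\Phi'}-\Phi+\Phi'\Big)\ge\frac18\int BMM_*\big(\sqrt\Phi-\sqrt{\Phi'}\big)^2 .
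\]

\smallskip
{\it Step 2. Estimates.} Let $\varkappa(t,x)^2=\int(\sqrt F-\sqrt\cF)^2dv$, so that $\int_\Omega\varkappa^2\le H$. By \eqref{wt} and the Cauchy--Schwarz inequality, $\int\jv M^{a-1}|R|\,dv\ls\varkappa$. Since $B\ls\jv\langle v_*\rangle$ and $|f-1|\le2|R|/M$, this gives
\begin{equation}\label{quad}
\int B(MM_*)^a|\Psi|\,d\omega dv_*dv\ls\varkappa^2,\qquad\int|S_0||f-1|\,dv\ls[S_0]\varkappa .
\end{equation}
By \eqref{H2} and $M'M_*'=MM_*$, we have $|\cF'\cF_*'-\cF\cF_*|\ls\ka\de(MM_*)^a$. So the first term on the right of \eqref{id} is $O(\de H)$.

For $S_1$, use Lemma \ref{coll} to write $S_1=\bL(M\varphi)$ with $|\varphi|\ls[S_1]M^{a-1}$. Then $|\{\varphi\}|\ls[S_1](MM_*)^{a-1}$, and
\[
\int S_1(f-1)\,dv=\frac14\int BMM_*\{\varphi\}\{f\}\,d\omega dv_*dv .
\]
Insert \eqref{alg}. By symmetry and \eqref{quad}, the part $\Psi'-\Psi$ contributes $O([S_1]\varkappa^2)=O(\de\varkappa^2)$. In the other part, factor $\Phi'-\Phi=(\sqrt{\Phi'}-\sqrt\Phi)(\sqrt{\Phi'}+\sqrt\Phi)$. By \eqref{wt},
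\[
\int B(MM_*)^{2a-1}(\Phi+\Phi')\,d\omega dv_*dv\ls\Big(\int\jv M^{2a-2}F\,dv\Big)^2\ls1 .
\]
After integration in $x$, this part is therefore $O(\|[S_1]\|_{L^2}\mathcal D^{1/2})$. Altogether,
\[
\de H'\ls\de H+\|[S_0]\|_{L^2}H^{1/2}+\ka\|[S_1]\|_{L^2}^2\ls\de(H+\cE^2).
\]
Gronwall's inequality gives $H\ls\eta^2$. Finally $R^2\ls\mu^b(\sqrt F-\sqrt\cF)^2$, so $\|R\|^2_{2,b/2}\ls H$. \hfill$\square$

\subsection{Weighted $L^\infty$-estimate for the remainder}
Let $\Omega_\ka=\ka^{-1}\Omega$. We denote by $(X,V)(\tau;x,v)$ the billiard trajectory in $\Omega_\ka$, followed backward from $(x,v)$ for a time $\tau$.

\begin{lemma}\label{geo}
Let $N\ge1$ and $\iota>0$. If $\ka$ is small in terms of $N,\iota,\Omega$, then for $N^{-1}\le\tau\le N$, almost every $x\in\Omega_\ka$, and bounded $\varphi\ge0$,
\[
\int_{|v|\le N}\varphi(X(\tau;x,v))\,dv\le\iota\|\varphi\|_{L^\infty}+C_N\|\varphi\|_{L^2(\Omega_\ka)} .
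\]
\end{lemma}

\noindent\textbf{Proof.} On trajectories without reflection, $X=x-\tau v$. This map is injective on $\{|v|\le N\}$ for small $\ka$ and has Jacobian $\tau^3$, so their contribution is at most $C_N\|\varphi\|_{L^2}$. It remains to consider reflections when $\operatorname{dist}(x,\pa\Omega_\ka)\le N^2$.

Choose coordinates with origin at the nearest boundary point and with $x=(0,0,x_3)$, $0<x_3\le N^2$. In any fixed ball, $\Omega_\ka$ is the region above the graph of a function which tends to $0$ in $C^2$ as $\ka\to0$, uniformly in the choice of the point. Discard the velocities with $|v_3|<\iota':=\iota/(2\pi N^2)$. Their measure is at most $\iota$. For small $\ka$, the backward rays with $v_3\le-\iota'$ do not meet the wall before time $N$.

Let $\mathcal C=\{|v|\le N,\ v_3\ge\iota'\}$, a convex set. For $v\in\mathcal C$, the ray $x-sv$ meets the graph once and transversally, at a time $s(v)$ which is $C^1$-close to $x_3/v_3$. The reflected ray moves away from the graph with vertical speed at least $\iota'/2$, so there is no second reflection before time $N$. Thus, when a reflection occurs,
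\[
X=\Xi(v):=x-s(v)v-(\tau-s(v))R_{x-s(v)v}v .
\]
As $\ka\to0$, $\Xi$ is uniformly $C^1(\mathcal C)$-close to the affine map $v\mapsto R_0(x-\tau v)$, where $R_0=\diag(1,1,-1)$. So $|D\Xi+\tau R_0|\le\tau/2$ for small $\ka$. By convexity $\Xi$ is injective on $\mathcal C$, and its Jacobian is at least $(\tau/2)^3$. A change of variables and the Cauchy--Schwarz inequality conclude the proof. \hfill$\square$

\begin{lemma}\label{inf}
There is $c_1\in(0,\frac12)$ such that, for small $\ka$, every solution on $[0,t_1]$, $t_1\le T$, with $\|R\|_{\infty,b}\le2c_1$ satisfies \eqref{e2} on $[0,t_1]$.
\end{lemma}

\noindent\textbf{Proof.} The remainder solves
\begin{equation}\label{Req}
\ka\cT R+\nu(M)R=K_MR+\Gamma-\ka S,\qquad\Gamma=Q(F-M,R)+Q(R,\cF-M).
\end{equation}
Let $h=|R|/\mu^b$ and $\bar h=\sup_{t\le t_1}\|R\|_{\infty,b}$. By \eqref{Qb}, \eqref{H2} and \eqref{wt},
\[
|\Gamma|+\ka|S|\ls\big((\ka+\bar h)\bar h+\ka\de\big)\jv\mu^b .
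\]
Pass to the time $s=t/(\de\ka)$ and the domain $\Omega_\ka$. Duhamel's formula and Lemma \ref{coll} give
\[
h\le C\mathfrak a+\cU h,\qquad\mathfrak a=\|R^\ini\|_{\infty,b}+(\ka+\bar h)\bar h+\ka\de,
\]
where
\[
\cU h(s,x,v)=\int_0^se^{-\nu_0\tau}\int\bar k\big(V(\tau;x,v),v'\big)\,h\big(s-\tau,X(\tau;x,v),v'\big)\,dv'd\tau .
\]
The operator $\cU$ is positive and bounded on $L^\infty$, so $h\le C\mathfrak a+\cU^2h$.

Let $\cU_N\le\cU$ be its part with $N^{-1}\le\tau\le N$, $|v'|\le N$ and $|V-v'|\ge N^{-1}$. By Lemma \ref{coll}, $\cU-\cU_N$ has norm $O(N^{-1})$. Hence $\cU^2h\le\cU_N^2h+C\bar h/N$. The kernel of $\cU_N$ is at most $CN$. With $\varphi_s(x)=\int_{|v''|\le N}h(s,x,v'')\,dv''$ we get
\[
\|\cU_N^2h\|_{L^\infty}\le C_N\sup_s\sup_{N^{-1}\le\tau\le N}\operatorname*{ess\,sup}_x\int_{|v'|\le N}\varphi_s(X(\tau;x,v'))\,dv' .
\]
We have $\|\varphi_s\|_{L^\infty}\le C_N\bar h$, and $\|\varphi_s\|_{L^2(\Omega_\ka)}\le C_N\ka^{-3/2}\eta$ by Lemma \ref{ent}. Lemma \ref{geo} now gives
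\[
\bar h\le C\mathfrak a+(CN^{-1}+C_N\iota)\bar h+C_N\ka^{-3/2}\eta .
\]
Choose $N$ large, then $\iota$ small, then $c_1$ and $\ka$ small, so that the terms containing $\bar h$ on the right are absorbed. \hfill$\square$

\subsection{Proof of Theorem \ref{stab}}
{\it Step 1. Existence.} Suppose that $F(t_0)\ge0$ and $\|R(t_0)\|_{\infty,b}\le c_1$. Starting from $F_0=\cF$, solve
\[
\ka\cT F_{k+1}+\nu(F_k)F_{k+1}=Q^+(F_k,F_k)
\]
with \eqref{BC} and the datum $F(t_0)$. All iterates are nonnegative. The functions $R_k=F_k-\cF$ satisfy
\[
\ka\cT R_{k+1}+\nu(F_k)R_{k+1}=K_MR_k+O\big((\ka+\|R_k\|_{\infty,b})\|R_k\|_{\infty,b}\jv\mu^b\big)-\ka S .
\]
If $\|R_k\|_{\infty,b}\le2c_1$ and $c_1,\ka$ are small, then $\nu(F_k)\ge\nu_0\jv/2$. On $[t_0,t_0+s_0\de\ka]$ we obtain
\[
\sup_t\|R_{k+1}\|_{\infty,b}\le c_1+C(s_0+\ka+c_1)\sup_t\|R_k\|_{\infty,b}+C\ka .
\]
The differences satisfy the same bound without the first and last terms. Take $c_1$ and $s_0$ small, and $\ka$ small compared with $c_1$. The iteration then converges to a solution with $\|R\|_{\infty,b}\le2c_1$. If $c_0$ is small, Lemma \ref{inf} improves this to $\|R\|_{\infty,b}\le c_1$ on the whole interval constructed so far. After finitely many steps we reach $T$, and \eqref{e1} and \eqref{e2} hold.

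\smallskip
{\it Step 2. Uniqueness.} Take two solutions with the same datum, both bounded in some $\|\cdot\|_{\infty,\beta}$, and divide their difference by $\mu^{\beta-Lt}$ for $t\le\beta/(2L)$. The weight produces a damping of size $L\jv^2$, while by \eqref{Qb} the collision terms grow only like $\jv$. For large $L$ the difference therefore vanishes on this interval. Repeating the argument covers $[0,T]$.

\smallskip
{\it Step 3. Proof of \eqref{e3}.} Let $h=R/\mu^{b'}$. We have $|F-M|+|\cF-M|\ls(\ka+c_0)\mu^b$. The function $\mu^b$ is a Maxwellian of temperature $1/b$, and $b'/b<1$. So Lemma \ref{coll}(1), applied with the exponent $b'$ to both $M$ and $\mu^b$, gives
\[
\mu^{-b'}|K_MR+\Gamma|\ls\int\bar k|h(v')|\,dv'+(\ka+c_0)\jv|h| .
\]
The kernel $\bar k$ is dominated by an integrable function of $v-v'$, so it is bounded on $L^2$. Also, for each $\iota>0$, $\|h\|_{L^2}^2\le\iota\|\jv^{1/2}h\|^2_{L^2}+C_\iota H$, as one sees by separating large and bounded velocities. The energy estimate for \eqref{Req} thus gives
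\[
\de\ka\frac d{dt}\|h\|_{L^2}^2+c\|h\|_{L^2}^2\ls H+\ka^2\|[S]\|_{L^2}^2\ls\eta^2,
\]
and \eqref{e3} follows. \hfill$\square$

\subsection{Proof of Theorem \ref{thm1}}
Let $\mathcal K$ be a closed ball about $0$ so small that $\frac1{2b}<\Theta<\frac1b$ on it. Take $b'=\frac12$ and $a$ as in Theorem \ref{stab}. Let $\cF$ be given by Proposition \ref{kin}, and set $F_*=\cF(0)$. Since $\mu^{2b}\ls\cF$, we have $\eta\ls\ka^{3/2}(\fd+\de\ve)$. For small $c_0$, Theorem \ref{stab} yields the unique solution. Interpolating between \eqref{e2} and \eqref{e3},
\begin{equation}\label{Rr}
\|R\|_{r,\frac12}\ls\ka^{3/r}(\fd+\de\ve),\qquad2\le r\le\infty .
\end{equation}

{\it Step 1. Upper bound.} Taylor's formula and \eqref{H2} give
\begin{equation}\label{Tay}
\cF=\mu+\de\Big\{\rho+u\cdot v+\theta\frac{|v|^2-3}2\Big\}\mu+O(\de^2\mu^b).
\end{equation}
By Lemma \ref{base} and Proposition \ref{fl},
\begin{equation}\label{UU}
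U=U^E+\ve\chi(d/d_*)\big(0,Y_1(t,y,d/\ve)\big)+O(\de+\ve^2).
\end{equation}
The layer term is $O(\ve^{1+1/r})$ in $L^r(\Omega)$. Together with \eqref{Rr}, this proves \eqref{rate}.

\smallskip
{\it Step 2. Lower bound.} Let $e=\de^{-1}(F-\mu)-\mathfrak g$ and assume \eqref{gen}. Each polynomial moment of $e$ is $O(E_r)$ in $L^r(\Omega)$. By \eqref{Rr}, each polynomial moment of $R/\de$ is $O(\de^{1/2}\ve^3)$ in $L^2(\Omega)$.

First test $e$ against $\mathsf P(v)=\big(v\otimes v-\frac13|v|^2I,\ |v|^4-10|v|^2+15\big)$. These moments of $\mu$ and $\mathfrak g$ vanish, while
\[
\int\mathsf PM\,dv=\de^2\big(u\otimes u-\tfrac13|u|^2I,\ 15\theta^2\big)+O(\de^3).
\]
By \eqref{gen}, $(u^E,\theta^E)\not\equiv0$. Using \eqref{H2} and \eqref{UU}, we get for small parameters
\begin{equation}\label{lo1}
CE_r\ge c\de-C\de(\de+\ve)-C\ka-C\de^{1/2}\ve^3\ge\tfrac c2\de-C\ve^6 .
\end{equation}

Next, by \eqref{gen} and \eqref{Y1}, $|\pa_zY_1|\ge c$ at a fixed point $(t_0,y_0,0)$ with $t_0\in[0,T]$. Since $Y_1$ is bounded in $C^2$, its norm in $L^2(\pa\Omega\times(0,1))$ at time $t_0$ is bounded below. By \eqref{Tay} and \eqref{UU}, on $\{d<\ve\}$ the moments of $e-R/\de$ against $(v,\frac13(|v|^2-3))$ equal $\ve Y_1+O(\de+\ve^2)$. H\"older's inequality on this set gives
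\[
C\ve^{\frac12-\frac1r}E_r\ge c\ve^{\frac32}-C\ve^{\frac12}(\de+\ve^2)-C\de^{\frac12}\ve^3 .
\]
Hence $E_r\ge c\ve^{1+1/r}-C\de$. Adding a small multiple of this inequality to \eqref{lo1} gives $E_r\ge c(\de+\ve^{1+1/r})$. \hfill$\square$

\subsection{Proof of Theorem \ref{thm2}}
We are in case (II), so $\ve=\sqrt\ka$. Let $\mathcal K$ be a compact neighbourhood of the range of $U^E$ on which $b\Theta<1$. Choose $a$ and $\cF$ as before, and set $F_*=\cF(0)$. Then $\eta\ls\ka^{3/2}(\fd+\ve)$, and Theorem \ref{stab} applies. By \eqref{e1} and \eqref{e2},
\[
\|R\|_{r,b/2}\ls\ka^{3/r}(\fd+\ve).
\]
By Propositions \ref{fl} and \ref{kin},
\[
\cF-M^E=\ve\chi(d/d_*)\,\pa_\mm M|_{\mm=U^E}\cdot\big(0,Y_1(t,y,d/\ve)\big)+O(\ve^2\mu^b).
\]
This proves the upper bound.

For the lower bound, note that the differential of $\mm\mapsto\int(1,v,|v|^2)M\,dv$ is invertible. As in Step 2 above, at some time the moments of $\cF-M^E$ have norm at least $c\ve^{3/2}$ in $L^2(\{d<\ve\})$, while those of $R$ are $O(\ve^3)$. H\"older's inequality gives the bound $c\ve^{1+1/r}$. \hfill$\square$

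\appendix
\section{Proof of Lemma \ref{coll}}\label{app}

{\it Step 1. The kernel.} The bound on $\nu(M)$ is immediate. The classical hard sphere formula \cite[Chapter 3]{Gla} shows that the kernel of $g\mapsto Q^+(M,g)+Q^+(g,M)$ is
\[
\frac{Ce^{\de\rho}}{\sqrt\Theta\,|\xi|}\exp\Big(-\frac{(s-s_0)^2}{2\Theta}\Big),\qquad s=\frac{v\cdot\xi}{|\xi|},\quad s_0=\frac{\de u\cdot\xi}{|\xi|}.
\]
Moreover $\mu^b(v')/\mu^b(v)=\exp\{\frac b2s^2-\frac b2(s-|\xi|)^2\}$. Since $b\Theta<1$ and $s_0$ is bounded, the product of these two expressions is at most $C|\xi|^{-1}e^{-c(s^2+|\xi|^2)}$. The weighted kernel of $g\mapsto\nu(g)M$ is $C|\xi|M(v)\mu^{-b}(v)\mu^b(v')\ls e^{-c(|v|^2+|v'|^2)}$, which obeys the same bound with a smaller $c$. In polar coordinates for $\xi$,
\[
\int\bar k\,dv'\ls\int_{\mathbb S^2}e^{-c(v\cdot\omega)^2}d\omega\ls\jv^{-1}.
\]

\smallskip
{\it Step 2. The inverse.} By translation and scaling in $v$ we may take $M=\mu$. Let $\mathsf X=\mu^aL^\infty$ and $\mathsf Y=\jv\mathsf X$, and let $\mathsf X_0,\mathsf Y_0$ be their microscopic subspaces. By Step 1 with $b=a$, the operator $\nu(\mu)^{-1}K_\mu$ on $\mathsf X$ is a norm limit of integral operators with continuous compactly supported kernels. So it is compact, and $\bL:\mathsf X\to\mathsf Y$ is Fredholm of index zero.

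Since $a>\frac12$, the identity $\int(g/\mu)\bL g\,dv=\frac14\int B\mu\mu_*\{g/\mu\}^2$ is valid on $\mathsf X$. It shows that $\ker\bL=\operatorname{span}\{1,v,|v|^2\}\mu$, which has dimension $5$. The range of $\bL$ lies in $\mathsf Y_0$, which has codimension $5$. Hence $\bL:\mathsf X_0\to\mathsf Y_0$ is an isomorphism, and (2) follows.

\smallskip
{\it Step 3. Dependence on the parameters.} The stability of $\sG$ under multiplication by $v$, $Q$ and $\bP$ follows from the definitions and \eqref{Qb}. Fix $\mm_0$ and $a\in(\frac12,1)$, and define the spaces of Step 2 with the weight $M(\mm_0)^a$. They do not depend on $\mm$. Near $\mm_0$, the map $\mm\mapsto M$ is smooth with values in $\mathsf X$. By \eqref{Qb}, $\bL:\mathsf X_0\to\mathsf Y_0$ depends smoothly on $\mm$, and so does its inverse. A microscopic element of $\sG$ is a smooth map into $\mathsf Y_0$ near $\mm_0$. Thus all $\mm$-derivatives of its image under $\bL^{-1}$ are $O(M(\mm_0)^a)$. For any $a'<a$ this is $O(M(\mm)^{a'})$ near $\mm_0$. Since $a<1$ and $\mm_0$ are arbitrary, (3) follows. \hfill$\square$

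\end{document}
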